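\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{prob}[lemma]{Problem}

\newcommand{\eps}{\varepsilon}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\A}{\mathcal{A}}

\title{The Lov\'asz Local Lemma in Log-Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Lov\'asz Local Lemma guarantees that a $k$-CNF formula is satisfiable if every clause meets at most $2^k/e$ clauses. The Moser--Tardos algorithm finds a solution by storing an assignment and repairing it repeatedly. How much of this memory is necessary?

We show that, for every fixed $\eps>0$, a solution can be found deterministically in $O(\log N)$ space whenever every clause meets at most $2^{(1-\eps)k}/e$ clauses. Here $N$ is the input length, and $k$ is unrestricted. This is the range of the deterministic polynomial-time algorithm of Chandrasekaran, Goyal and Haeupler. The result extends to bad events of probability at most $p$ that are given by decision trees of depth $O(\log(1/p))$.

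It follows that these problems can be solved in deterministic time $O(\log N)$ on an EREW PRAM. The previous bound in this range, for both space and parallel time, was $O(\log^2N)$.
\end{abstract}

\section{Introduction}

\subsection{Resampling Without Memory}

Take a $k$-CNF formula in which every clause shares variables with at most $d$ clauses, itself included. If $ed\le 2^k$, the Lov\'asz Local Lemma \cite{EL} says that the formula is satisfiable. Moser and Tardos \cite{MT} showed that a solution is easy to find: start from a random assignment, and keep redrawing the variables of a violated clause. This procedure holds a whole assignment in memory. A log-space machine can only hold a short seed, and must work out the current value of a variable again whenever it needs that value.

The obstacle is deciding what to resample. Overlapping clauses cannot be resampled together, so each round of the parallel Moser--Tardos algorithm resamples a maximal independent set (MIS) of violated clauses. Finding an MIS is not known to be possible in log-space. Luby's algorithm \cite{Luby} gives $O(\log^2N)$ space, or $O(\log^2N)$ time on an EREW PRAM.

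Haeupler and Harris \cite{HH} reduced the entire computation to one MIS, and obtained parallel time $O(\log^2N)$. They conjectured that parallel resampling algorithms need $\Omega(\log^2N)$ time (see \cite[Section 1.3]{Brandt}). There are algorithms that avoid the MIS \cite{Alon,CPS}, but they lose a constant factor in the exponent of $d$. We ask whether logarithmic space and logarithmic parallel time are possible without this loss.

\subsection{Our Contribution}

\paragraph{Log-space:} We answer the question affirmatively, with an exponent arbitrarily close to the optimal one. Throughout, $N$ is the input length and logarithms are in base two.

\begin{theorem}[$k$-SAT]\label{ksat}
For every fixed $\eps>0$, a deterministic log-space algorithm finds a satisfying assignment of any CNF formula in which every clause has $k$ distinct variables and shares variables with at most $2^{(1-\eps)k}/e$ clauses, itself included. The width $k$ may depend on the input.
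\end{theorem}

This is a special case of the next theorem, which also covers two-coloring of uniform hypergraphs.

\begin{theorem}[Local Lemma]\label{general}
Fix $0<\eps<1$ and $c\ge1$. Suppose we are given bad events over independent fair bits. Each has probability at most $p$, is specified by a decision tree of depth at most $c\log(1/p)$, and shares variables with at most $d$ events, itself included. If $ed\,p^{1-\eps}\le1$, then an assignment avoiding all the events can be found deterministically in $O(\log N)$ space.
\end{theorem}

\paragraph{Parallel time:} Every log-space computable function can be computed in logarithmic time on an EREW PRAM with polynomially many processors, by applying the Euler tour technique to the forest of configurations (see \cite{KR}). Hence we obtain:

\begin{corollary}\label{parallel}
The problems in Theorems \ref{ksat} and \ref{general} can be solved deterministically in $O(\log N)$ time on an EREW PRAM with polynomially many processors.
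\end{corollary}

So there is no $\Omega(\log^2N)$ barrier for $k$-SAT anywhere in the range of the deterministic algorithm of \cite{HH}. We do not settle the conjecture under the weaker assumption $epd(1+\eps)\le1$, which suffices for their randomized algorithm. Our hidden constants also grow very quickly as $\eps$ decreases.

\subsection{Related Work}

\paragraph{Deterministic and parallel algorithms:}
Beck \cite{Beck} gave the first algorithmic form of the Local Lemma. Alon \cite{Alon} parallelized it and obtained $\mathrm{NC}^1$ algorithms for several problems. His method allows $d=O(2^{k/8})$ for fixed $k$, and $d=O(2^{k/500})$ in general; see the comparison in \cite{CGH}. Moser and Tardos \cite{MT} derandomized their algorithm for constant $d$.

Chandrasekaran, Goyal and Haeupler \cite{CGH} handled unbounded $d$ by introducing slack in the exponent. Their parallel algorithm takes $O(\log^3N)$ time, under a decision tree hypothesis of the kind used in Theorem \ref{general}. The closest result to ours is the deterministic $O(\log^2N)$-time algorithm of \cite{HH}. Mishra and Tsintsilidas \cite{MTs} recently formalized it using uniform circuits of depth $O(\log^2N)$. Harris \cite{Harris} extended the parallel bound, up to lower-order factors, to more general criteria and to events computed by small automata. Our theorems do not cover those extensions.

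\paragraph{Local algorithms:}
Chung, Pettie and Su \cite{CPS} showed that when $epd^2<1$, it suffices to resample every violated event that has a smaller index than all its violated neighbors. The second phase of our algorithm uses their rule. Recent distributed algorithms \cite{Davies,Flin} take far fewer rounds, but their model does not charge for local memory or random bits.

\paragraph{Techniques:}
We use the resampling table of \cite{MT}, the witness DAGs of \cite{HH}, and the approach of \cite{CGH} to excluding large witnesses with almost independent bits. We bound the probability of auxiliary events during an execution as in \cite{HSS}. Treating a large conditional probability as a danger goes back to \cite{Beck}, and replacing many clauses by a common part resembles the sparsification lemma \cite{IPZ}. Our fingerprints are a simple version of those in the container method \cite{BMS,ST}. Our MIS routine implements the induced path argument of Gy\'arf\'as \cite{Gyarfas}.

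\section{Preliminaries}

Log-space computable functions are closed under a constant number of compositions. We use this fact, Reingold's log-space algorithm for undirected connectivity \cite{Reingold}, and the following consequence of small-bias generators.

\begin{lemma}[\cite{NN,AGHP}]\label{prg}
For all $m$ and $q$ there is a generator with $m$ output bits, whose seed length and space are $O(q+\log m)$, with the following property. Every event determined by at most $q$ output bits has at most twice the probability that it has under the uniform distribution.
\end{lemma}

We consider finite, ordered families of events over uniform bits $x_1,\dots,x_n$. Every event $A$ has a nonempty \emph{scope} $V(A)$, a set of variables that determines it. A family comes with a symmetric adjacency relation $\sim$, under which events with intersecting scopes are adjacent. Other events may be adjacent too. Every event is its own neighbor, and we ignore these loops when speaking of independent sets and induced paths.

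\begin{definition}[Execution]
A \emph{table} consists of bits $T(v,i)$ for all variables $v$ and all $i\ge0$. An \emph{execution} on $T$ starts from $x_v=T(v,0)$. In each round it chooses an independent set of events that currently occur, and \emph{resamples} them by advancing each variable in their scopes to its next table entry. A round is \emph{full} if every event occurring at its start is adjacent to a chosen event.
\end{definition}

The \emph{parents} of a resampling $z$ are the resamplings of adjacent events in earlier rounds. The \emph{past} of $z$ consists of $z$, its parents, their parents, and so on. The \emph{height} of $z$ is one more than the largest height of a parent, or $1$ if there is no parent. We identify $z$ with the pair consisting of its event and its height. The following form of a witness DAG will be convenient.

\begin{definition}[History]
A \emph{history} is a finite set $W$ of pairs $(A,j)$, with $j\ge1$, such that:
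\begin{itemize}
\item distinct pairs with adjacent events have different heights $j$;
\item if $(A,j)\in W$ and $j>1$, then $(B,j-1)\in W$ for some $B\sim A$.
\end{itemize}
Let $i_W(v,j)$ be the number of pairs in $W$ that have height less than $j$ and have $v$ in their scope. We call $W$ \emph{consistent} with $T$ if, for each $(A,j)\in W$, the event $A$ occurs under $x_v=T(v,i_W(v,j))$. The assignment left by $W$ is $x^W_v=T(v,i_W(v,\infty))$.
\end{definition}

\begin{lemma}\label{basic}
Histories and executions have the following properties.
\begin{enumerate}
\item[(a)] Any union of pasts in an execution on $T$ is a history consistent with $T$.
\item[(b)] For uniform $T$, a history $W$ and any event $F$, the probability that $W$ is consistent and $F$ holds at $x^W$ is $\Pr[F]\prod_{(A,j)\in W}\Pr[A]$.
\item[(c)] If the first $s$ rounds are full, the past of any later resampling has more than $s$ elements.
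\item[(d)] If some past has more than $t\ge1$ elements, there are an event $A$ and a union $W$ of pasts of resamplings of neighbors of $A$ such that $t\le|W|<2t$.
\end{enumerate}
\end{lemma}

\begin{proof}
A union of pasts is closed under taking parents, so it is a history. For each of its resamplings $z$, the earlier resamplings of any variable of $z$ belong to the union and have smaller height. The later ones have larger height. This proves (a).

In any history, the pairs involving $v$ have distinct heights. They therefore read distinct entries for $v$, and $x^W$ reads the next one. This proves (b).

For (c), we show by induction on $s$ that a resampling after round $s$ has height greater than $s$. The case $s=0$ is trivial. Let $A$ be the resampled event. If $A$ occurred at the start of round $s$, a neighbor was resampled in that round. Otherwise a variable of $A$ has been resampled since the start of that round. In both cases there is a parent after round $s-1$, and it has height at least $s$.

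For (d), take an earliest resampling whose past has more than $t$ elements, and let $A$ be its event. The pasts of its parents have at most $t$ elements each, and at least $t$ together. Add them one at a time until the union has at least $t$ elements.
\end{proof}

Suppose now that every event has at most $\Delta\ge2$ neighbors and $O(\log\Delta)$ variables. Call a rule for choosing events \emph{local} if a log-space procedure decides whether $A$ is chosen by asking whether certain events at distance $O(1)$ from $A$ occur. While a question is being answered, the procedure may retain only the name of $A$ and $O(\log\Delta)$ other bits.

\begin{lemma}\label{local}
Suppose the input lists the events with their truth tables, the adjacency relation, the needed part of $T$, and the current position of each variable in $T$. The assignment after $t$ further rounds of a local rule can be computed in space $O(\log N+t\log\Delta)$.
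\end{lemma}

The proof is a recursive simulation, which we give in Appendix \ref{app}.

\section{A Log-Space Algorithm for Sparse Formulas}

\subsection{Sparse formulas}

\begin{definition}[Sparse]
A CNF formula is \emph{$(k,\eps)$-sparse} if every clause $C$ has between $1$ and $k$ literals, on distinct variables, and every variable $v$ satisfies $\sum_{C\ni v}2^{-|C|}\le2^{-\eps k}$.
\end{definition}

\begin{theorem}\label{sparse}
For every fixed $0<\eps<1$ there are a constant $k_0$ and a deterministic log-space algorithm that, given $k\ge k_0$ and a $(k,\eps)$-sparse formula, outputs a satisfying assignment.
\end{theorem}

By decreasing $\eps$, we may take it to be rational. All constants in this section depend only on $\eps$.

Every clause has at least $\eps k$ literals. If $\eps k>\log N+2$, apply Lemma \ref{prg} with $q=\lfloor\log N\rfloor+2$. Each clause is then violated with probability less than $1/N$, so trying all seeds finds a solution. From now on we assume that $k\le(\log N+2)/\eps$.

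\subsection{High Level Proof Idea for Theorem \ref{sparse}}

Our first observation is that a constant number of full rounds is enough. The rule of \cite{CPS} loses in the exponent because it explains a resampling by an earlier one at distance two, which costs an extra factor of $d$ in a union bound. After $r$ full rounds, however, every resampling has a past with more than $r$ elements. Each element contributes a factor $2^{-\Omega(\eps k)}$, so $r=O(1/\eps)$ pays for the extra step. The rule then finishes in $O(\log N/k)$ rounds, each needing $O(k)$ bits of stack.

It remains to carry out the full rounds. For this we add bad events, called \emph{cores}. A core says that the values of $O(k)$ variables make a large group of overlapping events too likely. Cores may have cores of their own, up to a constant number of levels. An event yields to any of its cores that occurs, and we call the remaining occurring events \emph{active}.

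Active events of one level can still overlap a great deal, but they are unlikely to form a long \emph{induced} path. In such a graph, membership in an MIS can be decided by storing one induced path and the chosen vertices next to it. These fit in $O(\log N)$ bits. Finally, each way for the analysis to fail involves only $O(\log N)$ table entries, so the table can be generated from a short seed.

\subsection{Cores}

Set
\[
h=\lceil4/\eps\rceil,\qquad \delta=\frac{\eps}{10h+4},\qquad g=2^{\lfloor\delta k\rfloor},\qquad H=2^{\lceil\eps k/4\rceil},\qquad \beta=2^{-\eps k/2}.
\]
Define constants $K_0=1$ and $K_{i+1}=Q_iK_i$. We choose the integer $Q_i\ge2$, a power of two, so that for all large $k$ a set of size $K_ik$ has at most $g$ subsets of size at most
\[
f_i=1+k/\log Q_i.
\]
This is possible because the number of such subsets is at most $(eK_i\log Q_i)^{f_i}$, which is at most $2^{\delta k/2+O(1)}$ once $Q_i$ is large. We take $k_0$ large enough that these bounds hold for all $i<h$, and that
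\begin{equation}\label{params}
g\ge\max\{K_hk,\ h^2,\ 12\cdot2^{\delta k/2}\},\qquad 2^{\eps k/8}\ge512.
\end{equation}
In particular $Q_i\le g$ for $i<h$, and $12\beta\le1/2$. The choice of $\delta$ gives $g^{5h+2}\le2^{\eps k/2}$, and hence
\begin{equation}\label{gain}
\beta\le1/g,\qquad \beta gH\le2g\,2^{-\eps k/4}\le1/g^2.
\end{equation}

We construct families $\A_0,\dots,\A_h$, called \emph{levels}, and give each event a weight $\mu(A)$. Level $0$ has one event for each clause $C$. It says that $C$ is violated, and it has weight $2^{-|C|}$. Once level $i$ is defined, put
\[
\mu_i(S)=\sum_{A\in\A_i:\ S\subseteq V(A)}\mu(A).
\]
For $i<h$, a \emph{fingerprint} of $A\in\A_i$ is a nonempty set $S\subseteq V(A)$ with $|S|\le f_i$. Its \emph{closure} is
\[
\cl(S)=\{u:\ \mu_i(S\cup\{u\})>\mu_i(S)/Q_i\}.
\]
Note that $S\subseteq\cl(S)$. We call $S$ \emph{heavy} if $\mu_i(S)\ge H^{i+1}2^{-k}$, and \emph{light} otherwise. These notions depend on the level, which will always be clear.

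\begin{definition}[Core]
For every set $S$ that is a heavy fingerprint at level $i$, level $i+1$ has one event $E_S$. It has scope $\cl(S)$ and weight $g^2\mu_i(S)$, and it occurs when
\[
\sum_{B\in\A_i:\ S\subseteq V(B)}\Pr[B\mid x_{\cl(S)}]>g^{-2}.
\]
The \emph{cores of $A$} are the events $E_S$ for the heavy fingerprints $S$ of $A$. An event is \emph{active} if it occurs and none of its cores occurs.
\end{definition}

\begin{lemma}\label{levels}
For $0\le i\le h$, every $A\in\A_i$ and every variable $u$ satisfy
\[
|V(A)|\le K_ik,\qquad \mu(A)\ge\max\{\Pr[A],\ H^i2^{-k}\},\qquad \mu_i(\{u\})\le\lambda_i:=g^{4i}2^{-\eps k}.
\]
Level $h$ is empty.
\end{lemma}

\begin{proof}
At level $0$ the bounds follow from sparsity. Assume them at level $i<h$. Each event of that level then has at most $g$ fingerprints. Since $\sum_u\mu_i(S\cup\{u\})\le K_ik\,\mu_i(S)$, we have $|\cl(S)|\le Q_iK_ik$.

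The sum defining $E_S$ has expectation at most $\mu_i(S)$, so Markov's inequality gives $\Pr[E_S]\le\mu(E_S)$. Heaviness gives $\mu(E_S)\ge H^{i+1}2^{-k}$. Summing over heavy fingerprints,
\[
\mu_{i+1}(\{u\})=g^2\sum_{S:\,u\in\cl(S)}\mu_i(S)\le g^2Q_i\sum_S\mu_i(S\cup\{u\})\le g^3Q_i\,\mu_i(\{u\})\le\lambda_{i+1}.
\]
The second inequality holds because an event containing $u$ is counted at most once for each of its fingerprints.

An event of level $h$ would have weight at least $H^h2^{-k}\ge1$. This is impossible, since $\lambda_h<1$.
\end{proof}

It follows that a light fingerprint lies in the scopes of fewer than $H$ events of its level. The next lemma lets us describe any overlap with an event using one of only $g$ sets.

\begin{lemma}\label{finger}
For every event $A$ and nonempty $J\subseteq V(A)$, there is a fingerprint $S$ of $A$ with $S\subseteq J\subseteq\cl(S)$.
\end{lemma}

\begin{proof}
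Let $A$ have level $i$. Start with one element of $J$, so that $\mu_i(S)\le1$. While some $u\in J$ has $\mu_i(S\cup\{u\})\le\mu_i(S)/Q_i$, add it to $S$. We always have $\mu_i(S)\ge\mu(A)\ge2^{-k}$, so there are at most $k/\log Q_i$ additions.
\end{proof}

We will resample events from all levels. Define the \emph{extended scope} recursively by
\[
V^*(A)=V(A)\cup\bigcup_{E\text{ a core of }A}V^*(E),
\]
and let $A\sim B$ if $V^*(A)\cap V^*(B)\ne\emptyset$. Resampling $A$ still advances only the variables in $V(A)$.

\begin{lemma}\label{degree}
Every event $A$ satisfies $\sum_{B\sim A}\mu(B)\le\beta$ and has at most $2^k$ neighbors. The total number $M$ of events is polynomial in $N$. The events, their truth tables, their cores and their adjacencies can be listed in log-space.
\end{lemma}

\begin{proof}
Every event has at most $g$ variables and at most $g$ cores. Thus $|V^*(A)|\le g+\dots+g^h\le g^{h+1}$.

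Let $\Lambda_i(u)$ be the total weight of the events $B\in\A_i$ with $u\in V^*(B)$. Such a $B$ either has $u$ in its scope, or has a core $E_S$ with $u\in V^*(E_S)$. The events having the core $E_S$ weigh $\mu_i(S)\le\mu(E_S)$ in total. Hence $\Lambda_i(u)\le\lambda_i+\Lambda_{i+1}(u)$, and so $\sum_i\Lambda_i(u)\le h^2\lambda_h\le g\lambda_h$. Summing over $u\in V^*(A)$ gives
\[
\sum_{B\sim A}\mu(B)\le g^{h+2}\lambda_h=g^{5h+2}2^{-\eps k}\le\beta.
\]
All weights are at least $2^{-k}$, which bounds the number of neighbors. The events containing a given variable are pairwise adjacent, so $M\le n2^k$.

To compute one level from the previous one, represent a fingerprint by the first event containing it and a mask of $O(k)$ bits. Weights and conditional probabilities are dyadic rationals with $O(k)$ bits. They can be computed exactly by looping over the events and over the assignments to a scope. This takes space $O(k+\log N)=O(\log N)$, and there are constantly many levels. Extended scopes and adjacencies are then found by following chains of fewer than $h$ cores.
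\end{proof}

\begin{lemma}\label{full}
A round that resamples a maximal independent set of the active events is full.
\end{lemma}

\begin{proof}
Suppose $A$ occurs. Pass repeatedly to an occurring core until none is available. This ends at an active event $E$ with $V^*(E)\subseteq V^*(A)$. Some chosen event is adjacent to $E$, and it is then adjacent to $A$.
\end{proof}

\subsection{Long induced paths are unlikely}

A \emph{level path} is a sequence of distinct events, all from one level, that forms an induced path under $\sim$.

\begin{lemma}\label{paths}
To every level path $P=(A_1,\dots,A_\ell)$ we can assign an event $F_P$ that holds whenever all the $A_j$ are active. It depends on $O(k\ell)$ variables, all in $\bigcup_jV^*(A_j)$. Summing over the level paths with $\ell$ events,
\[
\sum_P\Pr[F_P]\le M(3/g)^{\ell-1}.
\]
\end{lemma}

\begin{proof}
We give each position $j$ a type, a condition $F_j$, and a set $U_j$ of variables that determines $F_j$. All three depend only on $A_1,\dots,A_j$. Position $1$ is \emph{skipped}. A skipped position imposes no condition and has $U_j=\emptyset$.

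A position $j\ge2$ is \emph{free} if position $j-1$ is skipped or if $V(A_j)\cap V(A_{j-1})=\emptyset$. In this case $F_j$ says that $A_j$ occurs, and $U_j=V(A_j)$.

Otherwise, use Lemma \ref{finger} to take the first fingerprint $S_j$ with
\[
S_j\subseteq V(A_j)\cap V(A_{j-1})\subseteq\cl(S_j).
\]
It is a fingerprint of both events. If it is light, position $j$ is skipped. If it is heavy, position $j$ is \emph{heavy}. Then $F_j$ says that $A_j$ occurs and $E_{S_j}$ does not, and $U_j=V(A_j)\cup\cl(S_j)$.

Let $F_P$ be the conjunction of the $F_j$. Only the bound on the sum needs proof.

\medskip\noindent\textbf{Adding one event:}
Fix $A_1,\dots,A_{j-1}$, and condition on arbitrary values of the variables in $U=U_1\cup\dots\cup U_{j-1}$. Let $B$ be a possible choice of $A_j$. Since the path is induced, $V(B)$ is disjoint from $V^*(A_1),\dots,V^*(A_{j-2})$. These sets contain $U_1,\dots,U_{j-2}$. If position $j-1$ is heavy, they also contain $\cl(S_{j-1})$, because $E_{S_{j-1}}$ is a core of $A_{j-2}$. Consequently $V(B)\cap U\subseteq V(A_{j-1})$, and $V(B)\cap U$ is empty if position $j-1$ is skipped.

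We sum the conditional probability of $F_j$ over the choices of $B$ that give each type.
\begin{itemize}
\item \emph{Free.} Here $V(B)\cap U=\emptyset$, so the sum is at most $\beta$ by Lemma \ref{degree}.
\item \emph{Heavy.} Fix $S_j=S$, and condition also on the values in $\cl(S)$. If $E_S$ occurs, every term is zero. Otherwise, since $V(B)\cap U\subseteq\cl(S)$, the term for $B$ is $\Pr[B\mid x_{\cl(S)}]$, and these terms sum to at most $g^{-2}$. There are at most $g$ fingerprints $S$ of $A_{j-1}$, so the total is at most $1/g$.
\item \emph{Skipped.} The scope of $B$ contains a light fingerprint of $A_{j-1}$, so there are at most $gH$ choices.
\end{itemize}

\noindent\textbf{Summing over paths:}
Fix one of the at most $3^{\ell-1}$ sequences of types. By induction on $j$, its contribution is at most $M$ times the product of the above bounds over positions $2,\dots,\ell$. Every skipped position before $\ell$, including position $1$, is followed by a free position. So among $2,\dots,\ell$ there are at least as many free positions as skipped ones. Pair each of these skipped positions with a free one. By \eqref{gain}, the product is at most $g^{-(\ell-1)}$.
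\end{proof}

\subsection{Good tables}

For a history $W$, write $\mu(W)=\prod_{(A,j)\in W}\mu(A)$. Given also a nonempty set $Y$ of events, form a graph on the disjoint union of $Y$ and $W$ by joining elements whose events are adjacent. We call $(Y,W)$ \emph{connected} if this graph is connected. The elements of $Y$ serve only as links and need not occur.

\begin{lemma}\label{count}
The following bounds hold.
\begin{enumerate}
\item[(a)] The sum of $\mu(W)$ over connected $(Y,W)$ with $|Y|=a$ and $|W|=b$ is at most $M16^{a+b}2^{ka}\beta^b$.
\item[(b)] For fixed $Y$, the sum of $\mu(W)$ over all $W$ with $(Y,W)$ connected is at most $2\cdot4^{|Y|}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let each $(A,j)\in W$ with $j>1$ point to one pair $(B,j-1)\in W$ with $B\sim A$. The pointers form a forest. They determine all heights, since a pair has height $j$ exactly when $j-1$ pointers can be followed from it.

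For (a), extend the pointers to a spanning tree rooted at an element of $Y$, and order the children of each node. Label each node with its event. Give each nonroot node one of four marks: it lies in $Y$, or it lies in $W$ and the edge above it is an upward pointer, a downward pointer, or not a pointer. This data determines $(Y,W)$. There are at most $4^{a+b}$ tree shapes and $4^{a+b}$ markings. Now sum over the labels, starting from the leaves. Given the label above it, a node of $W$ contributes at most $\beta$, and a node of $Y$ has at most $2^k$ choices. The root has $M$ choices.

For (b), extend the pointers to a spanning forest with exactly one element of $Y$ in each tree. Such a forest is obtained by contracting $Y$ to a vertex and taking a spanning tree. The roots now have known labels. For $|W|=b$ there are at most $4^{|Y|+b}$ shapes and $3^b$ markings. The total is at most $4^{|Y|}\sum_{b\ge0}(12\beta)^b\le2\cdot4^{|Y|}$.
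\end{proof}

Let $r=\lceil8/\eps\rceil$ and $t=\lceil c_0\lceil\log N\rceil/k\rceil$, where $c_0$ is a sufficiently large constant. Since $k=O(\log N)$, we have $kt=O(\log N)$, and we may assume $t\ge r$.

\begin{definition}[Good table]
A table is \emph{good} if neither of the following exists.
\begin{enumerate}
\item[(G1)] A connected $(Y,W)$ with $W$ consistent, $t\le|W|\le(r+1)t$, and $|Y|\le|W|/r$.
\item[(G2)] A level path $P$ with $t$ events and a consistent history $W$ with $|W|\le rt$, such that $(P,W)$ is connected and $F_P$ holds at $x^W$.
\end{enumerate}
\end{definition}

Each candidate in (G1) or (G2) refers to $O(kt)$ entries $T(v,i)$, all with $i\le(r+1)t$. We generate the entries with $i\le(r+1)t$ by Lemma \ref{prg}, with $q=O(kt)$ large enough to cover any one candidate. All other entries are zero. The seed has length $O(\log N)$.

\begin{lemma}\label{exists}
At least half of the seeds give a good table.
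\end{lemma}

\begin{proof}
First sum the probabilities of the candidates for a uniform table, using Lemma \ref{basic}(b). In (G1) with $|W|=b$, the size $a$ of $Y$ is at most $\eps b/8$ and takes at most $b\le2^b$ values. By Lemma \ref{count}(a) and \eqref{params}, the sum is at most
\[
M\sum_{b\ge t}\bigl(512\cdot2^{\eps k/8}\beta\bigr)^b\le M\sum_{b\ge t}2^{-\eps kb/4}\le2M2^{-\eps kt/4}.
\]
By Lemmas \ref{paths} and \ref{count}(b), the sum for (G2) is at most
\[
2\cdot4^t\cdot M(3/g)^{t-1}=8M(12/g)^{t-1}\le8M2^{-\delta k(t-1)/2}.
\]
As $M$ is polynomial in $N$, both sums are at most $1/8$ for large $c_0$. The generator at most doubles each term.
\end{proof}

\begin{lemma}\label{conseq}
At every stage of every execution on a good table:
\begin{enumerate}
\item[(a)] every past has at most $t$ elements;
\item[(b)] every level path of active events has fewer than $t$ events;
\item[(c)] for every such path $P$, any independent set of occurring events, each adjacent to an event of $P$, has fewer than $rt$ elements.
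\end{enumerate}
\end{lemma}

\begin{proof}
If (a) fails, Lemma \ref{basic}(d) gives a pair $(\{A\},W)$ as in (G1).

Next let $P$ be any level path with at most $t$ events. Let $W_P$ be the union of the pasts of all resamplings so far of events adjacent to an event of $P$. We claim that $|W_P|<rt$. Otherwise, add these pasts one at a time until the union $W$ has at least $rt$ elements. By (a), $|W|<(r+1)t$, so $(P,W)$ is as in (G1).

For (b), it suffices to exclude a level path $P$ of exactly $t$ active events. The history $W_P$ includes every resampling of a variable in the extended scopes of $P$. On those variables the current assignment therefore equals $x^{W_P}$. Hence $F_P$ holds at $x^{W_P}$, and we have an instance of (G2).

For (c), stop the execution and append one round that resamples the independent set. This is again an execution on the same table, and all the new resamplings lie in its set $W_P$. The claim gives the bound.
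\end{proof}

\subsection{Independent sets in graphs without long induced paths}

For a set $P$ of vertices in a graph, let $\Gamma[P]$ consist of $P$ and its neighbors.

\begin{lemma}\label{mis}
Let $G$ be a graph with $m$ vertices and degrees at most $\Delta\ge2$. Suppose that every induced path $P$ has at most $b$ vertices, and that every independent subset of $\Gamma[P]$ has at most $b$ vertices. Then an MIS of $G$ can be computed in space $O(\log m+b\log\Delta)$.
\end{lemma}

\begin{proof}
We define an order on the vertices, and then show how to evaluate the greedy MIS for that order.

\medskip\noindent\textbf{The order:}
Given a vertex $w$, let $G_0$ be its component and let $p_1$ be the least vertex of $G_0$. For $i=1,2,\dots$, put $Z_i=G_{i-1}\cap\Gamma[p_i]$. If $w\in Z_i$, stop and say that $w$ has \emph{rank} $i$. Otherwise let $G_i$ be the component of $w$ in $G_{i-1}\setminus Z_i$, and let $p_{i+1}$ be the least vertex of $Z_i$ with a neighbor in $G_i$. Such a vertex exists because $G_{i-1}$ is connected and $Z_i$ is nonempty. Its choice makes $Z_{i+1}$ nonempty in turn.

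By induction, $G_i$ is the component of $w$ in $G\setminus\Gamma[\{p_1,\dots,p_i\}]$. The vertex $p_{i+1}$ lies in $\Gamma[p_i]$, and differs from $p_i$ because it has a neighbor in $G_i$. It also lies in $G_{i-1}$, so it is outside $\Gamma[\{p_1,\dots,p_{i-1}\}]$. Thus the $p_i$ form an induced path, and $w$ has some rank $j\le b$. Order all vertices by rank, breaking ties by index, and let $I$ be the greedy MIS for this order.

\medskip\noindent\textbf{Only the sets $Z_i$ matter:}
A vertex $y\in G_{i-1}$ produces the same $Z_1,\dots,Z_i$ as $w$. Its rank is $i$ if $y\in Z_i$, and is larger otherwise. Since each $G_l$ is a component of $G_{l-1}\setminus Z_l$, every neighbor of a vertex in $Z_i$ lies in $Z_1\cup\dots\cup Z_{i-1}\cup G_{i-1}$. Its neighbors of rank at most $i$ therefore lie in $Z_1\cup\dots\cup Z_i$. So running the greedy algorithm on $Z_1,\dots,Z_j$ alone, in this order, correctly decides whether $w\in I$.

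\medskip\noindent\textbf{Space:}
Store $p_1$, and store each $p_{i+1}$ by its position in $\Gamma[p_i]$. Given the path, membership in $G_i$ and $Z_i$ can be tested by Reingold's algorithm. Store each chosen vertex of $Z_i$ by its position in $\Gamma[p_i]$ as well. The chosen vertices form an independent subset of $\Gamma[\{p_1,\dots,p_j\}]$, so there are at most $b$ of them. The total space is $O(\log m+b\log\Delta)$.
\end{proof}

\subsection{Algorithm and Analysis}

Algorithm \ref{alg} describes the computation as a sequence of stages. As usual in log-space composition, the output of a stage is recomputed whenever a later stage reads it.

\begin{algorithm}[ht]
\caption{Satisfying a $(k,\eps)$-sparse formula, for $k_0\le k\le(\log N+2)/\eps$.}\label{alg}
\begin{algorithmic}[1]
\State Construct $\A_0,\dots,\A_{h-1}$ and the relation $\sim$.
\For{each seed, with table $T$}
  \State Start from $x_v=T(v,0)$.
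  \For{$r$ rounds}\Comment{first phase}
    \State $I\gets\emptyset$.
    \For{$i=0,\dots,h-1$}
      \State Let $G$ be the graph of active events of level $i$ with no neighbor in $I$.
      \State Add to $I$ an MIS of $G$, found by Lemma \ref{mis} with $b=rt$.\label{line:mis}
    \EndFor
    \State Resample $I$.
  \EndFor
  \For{$t$ rounds}\Comment{second phase}
    \State Resample each occurring event that has no occurring neighbor of smaller index.
  \EndFor
  \If{the assignment satisfies the formula} output it and halt.\EndIf
\EndFor
\end{algorithmic}
\end{algorithm}

In line \ref{line:mis}, we abandon the current seed if the stored path or the stored independent set ever has more than $b$ vertices.

\begin{lemma}\label{main}
Algorithm \ref{alg} uses $O(\log N)$ space and outputs a satisfying assignment.
\end{lemma}

\begin{proof}
We first bound the space. We then show that every good table yields a solution, which suffices by Lemma \ref{exists}.

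\medskip\noindent\textbf{The space is logarithmic:}
The seed has $O(\log N)$ bits, and line 1 is in log-space by Lemma \ref{degree}. Represent the state of an execution by the position of each variable in the table. Line \ref{line:mis} uses space $O(\log N+rtk)=O(\log N)$. Since $r$ and $h$ are constants, the first phase is a composition of constantly many log-space functions.

The rule of the second phase is local, since it only scans the neighbors of an event. By Lemma \ref{local}, that whole phase takes space $O(\log N+tk)=O(\log N)$. The final test is also in log-space.

\medskip\noindent\textbf{The first $r$ rounds are full:}
Let $T$ be good. By Lemma \ref{conseq}(b) and (c), each graph $G$ satisfies the hypotheses of Lemma \ref{mis}, so the seed is not abandoned. After all levels have been processed, $I$ is an MIS of the active events. Lemma \ref{full} now applies.

\medskip\noindent\textbf{No event occurs at the end:}
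Suppose $A$ is resampled in round $s+1$, where $s>r$. Then some event resampled in round $s$ has a common neighbor with $A$. Otherwise round $s$ changed no variable in the scope of any neighbor of $A$. The rule would then have chosen $A$ in round $s$ as well, and $A$ has a common neighbor with itself.

Now assume that something is resampled in round $r+t$. Working backwards gives resamplings $z_1,\dots,z_t$, with $z_i$ in round $r+i$, such that consecutive events have a common neighbor. Let $j$ be least such that the union $W$ of the pasts of $z_1,\dots,z_j$ has at least $t$ elements. By Lemma \ref{conseq}(a), $|W|<2t$.

Each connected component of $W$ contains the whole past of some $z_i$. By Lemma \ref{basic}(c), that past has more than $r$ elements. So $W$ has at most $|W|/r$ components. Put the event of $z_1$ into a set $Y$. Whenever $z_i$, for $2\le i\le j$, lies in a component containing none of $z_1,\dots,z_{i-1}$, add to $Y$ a common neighbor of the events of $z_{i-1}$ and $z_i$. Then $(Y,W)$ is connected and $|Y|\le|W|/r$. This is an instance of (G1), a contradiction.

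Thus nothing is resampled in round $r+t$. If any event occurred at that point, the one with the least index would have been chosen. Hence no event occurs, and in particular no clause is violated.
\end{proof}

This proves Theorem \ref{sparse}.

\subsection{Why we cannot resample only the clauses}

Take a $2^{0.9k}$-regular graph, and give each vertex its own block of $k/2$ variables. For each edge, form the disjunction of the variables in its two blocks. This formula is $(k,0.1)$-sparse. Under a random assignment, a $2^{-k/2}$ fraction of the blocks are all false. The violated clauses are the edges between these blocks, and they form a graph of typical degree $2^{0.4k}$. An MIS of violated clauses is a maximal matching in this graph, whose paths can be very long. So Lemma \ref{mis} does not help.

In our construction, each single variable is a heavy fingerprint whose closure is its block. The corresponding core says that the block is all false. Every violated clause yields to such a core, and cores from different blocks are not adjacent. The algorithm therefore redraws the false blocks, and never has to find the matching.

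\section{From Sparse Formulas to Decision Trees}

We now prove Theorem \ref{general}. Theorem \ref{ksat} is the case $p=2^{-k}$ and $c=1$. As usual, a decision tree queries no variable twice along a branch. Discard the events of probability zero, and let $k$ be the largest depth of a remaining tree. Let $k_0$ be the constant of Theorem \ref{sparse} for the parameter $\eps/c$.

\subsection{Deep Trees}

Suppose $k\ge k_0$. For each leaf at which a bad event occurs, write the clause that forbids the branch to that leaf. This takes log-space. The values $2^{-|C|}$ for the clauses of one tree sum to the probability of its event. Each variable belongs to at most $d$ trees, so
\[
\sum_{C\ni v}2^{-|C|}\le dp\le p^\eps\le2^{-\eps k/c}.
\]
The formula is $(k,\eps/c)$-sparse, and Theorem \ref{sparse} solves it.

\subsection{Shallow Trees}

Suppose $k<k_0$. Each event has fewer than $2^{k_0}$ variables and probability at least $2^{-k_0}$, so $d\le2^{k_0}$. In this case the usual analysis \cite{MT,CGH,HH} applies, and we only need to check the space. We add no cores, and let $A\sim B$ when their scopes meet. Note that $p\le1/e$, so $edp\le p^\eps\le e^{-\eps}$.

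\medskip\noindent\textbf{A local rule with full rounds:}
For each $i\le d$, let every event point to its $i$th neighbor of larger index, if there is one. This gives $d$ forests. Color each event by the parities of its distances to its $d$ roots. The coloring is proper, uses at most $2^d$ colors, and is computable in log-space. In each round, choose an MIS of the occurring events greedily, one color at a time. This rule is local and every round is full. By Lemma \ref{local}, we can simulate $O(\log N)$ rounds in log-space.

\medskip\noindent\textbf{Some seed succeeds:}
Suppose a resampling takes place in round $t+1$. By Lemma \ref{basic}(a), (c) and (d), there are an event $A$ and a consistent history $W$ of size $b\in[t,2t)$ such that every pair with no higher adjacent pair has its event adjacent to $A$. Remove these pairs as a first layer, and repeat on the remaining pairs. Each layer is independent, and every pair in a later layer has a neighbor in the preceding layer.

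Attach the first layer to $A$, and attach every other pair to such a neighbor. We obtain a tree in which the children of each node are labeled by distinct neighbors of its event. The tree determines the layers, hence the order of any two adjacent pairs, and hence $W$. A $d$-ary tree has at most $(ed)^{b+1}$ subtrees with $b+1$ nodes that contain the root. For a uniform table, the probabilities that these histories are consistent therefore sum to at most
\[
N\sum_{b\ge t}(ed)^{b+1}p^b\le Ned\sum_{b\ge t}e^{-\eps b}.
\]
This is less than $1/2$ for some $t=O(\log N)$. Each of the histories reads $O(\log N)$ table entries. By Lemma \ref{prg}, some seed of length $O(\log N)$ makes all of them inconsistent, and for that seed no event occurs after $t$ rounds. Trying all seeds completes the proof of Theorem \ref{general}. \qed

\section{Discussion}

We use the slack in the exponent to keep witnesses short and to pay for the cores. It is natural to ask how much of it is needed, even for randomized algorithms.

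\begin{prob}
Can $k$-CNF formulas with $ed(1+\eps)\le2^k$ and unrestricted $k$ be satisfied in $o(\log^2N)$ time on a randomized EREW PRAM with polynomially many processors?
\end{prob}

Our fingerprints also require the number of variables in a clause to be comparable to $\log(1/p)$. This excludes the large deviation events treated in \cite{Harris}, as well as formulas whose clauses have very different widths.

\begin{prob}
Does Theorem \ref{general} extend to events computed by small automata, or to the asymmetric Local Lemma with slack in the exponent?
\end{prob}

Finally, the scopes grow rapidly from one level to the next. In comparison, the deterministic algorithms of \cite{CGH,HH} need only $N^{O(1/\eps)}$ work.

\begin{prob}
Can the space in Theorem \ref{ksat} be reduced to $O(\eps^{-1}\log N)$?
\end{prob}

\appendix

\section{Simulating a Local Rule}\label{app}

\begin{proof}[Proof of Lemma \ref{local}]
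Number the rounds to be simulated $1,\dots,t$. We use three mutually recursive procedures.
\begin{itemize}
\item $\textsc{Position}(v,s)$ returns the position of $v$ in the table after round $s$. For $s=0$ it reads the input. Otherwise it calls $\textsc{Chosen}(A,s)$ for each of the at most $\Delta$ events containing $v$, and keeps one bit saying whether any was chosen. It then calls $\textsc{Position}(v,s-1)$ and adds that bit to the answer.
\item $\textsc{Occurs}(A,s)$ calls $\textsc{Position}(v,s)$ for each $v\in V(A)$, and immediately replaces each answer by the corresponding table bit. It then consults the truth table of $A$.
\item $\textsc{Chosen}(A,s)$ runs the local rule, answering its questions by calls to $\textsc{Occurs}(B,s-1)$.
\end{itemize}
The recursion has depth $O(t)$. No procedure holds a table position while it makes another call, so one shared register suffices for return values.

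The argument of each call is specified, relative to that of its caller, by $O(1)$ positions in scopes, neighbor lists or occurrence lists. This takes $O(\log\Delta)$ bits. Full names and the round number are recovered when needed by scanning the stack from the initial call, using shared logarithmic workspace. Every stack frame therefore has $O(\log\Delta)$ bits. We output $T(v,\textsc{Position}(v,t))$ for each variable $v$.
\end{proof}

\end{document}
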